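\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\sol}{\mathrm{sol}}
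\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Analytic rank zero for abelian twists of elliptic curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F$, and let $\chi$ be any finite order character of $G_F$. We prove that if $L(E,\chi,1)\neq0$, then $\chi$ does not occur in the Mordell--Weil group of $E$. This extends a theorem of Kato from $\QQ$ to all totally real fields. No Euler system for the twist is used. Instead we apply Wan's lower bound for Selmer groups over auxiliary cyclic extensions, and turn it into an upper bound by counting zeros in a small $p$-adic disc.
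\end{abstract}

\subjclass[2020]{11G40 (primary); 11R23, 11F41 (secondary)}
\keywords{Birch and Swinnerton-Dyer conjecture, totally real fields, Selmer groups, Iwasawa theory}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field and let $E/F$ be a modular elliptic curve without complex multiplication over $\overline\QQ$. Let $\chi$ be a finite order character of $G_F$, and let $F_\chi$ be the cyclic extension that it cuts out. The equivariant Birch and Swinnerton-Dyer conjecture predicts that $\ord_{s=1}L(E,\chi,s)$ is the multiplicity of $\chi$ in $E(F_\chi)\otimes\CC$.

We prove this prediction when the order of vanishing is zero. There is no condition on $F$, on the conductor of $E$, or on the order, conductor or signature of $\chi$.

Self-dual twists have been studied extensively:
\begin{itemize}
\item For $\chi^2=1$ the result is known over every totally real field, by work of Zhang \cite{Zh}, Longo \cite{Lo} and Nekov\'a\v{r} \cite{Ne}. These papers extend the methods of Kolyvagin \cite{Ko} and Bertolini--Darmon \cite{BD}.
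\item Darmon and Rotger \cite{DR} treat curves over $\QQ$ twisted by certain self-dual Artin representations, including those induced from ring class characters of real quadratic fields.
\end{itemize}
For twists which are not self-dual, the known results concern base fields of degree at most two:
\begin{itemize}
\item Kato \cite[Corollary 14.3]{Ka} settled the case $F=\QQ$.
\item Bertolini, Darmon and Rotger \cite{BDR} treat curves over $\QQ$ twisted by odd two-dimensional Artin representations; see also \cite{KLZ}. Characters of mixed signature of real quadratic fields give rise to such representations.
\item Loeffler and Zerbes \cite[Theorem D]{LZ} treat the case in which $F$ is real quadratic, $E$ is not a $\QQ$-curve, and $\chi$ is the restriction of a Dirichlet character.
\end{itemize}

These proofs rest on global cohomology classes attached to the twist, and no such classes are known for general $F$ and $\chi$. What is available for every $F$ is Wan's extension \cite{Wan} of the divisibility of Skinner and Urban \cite{SU}. It says that the zeros of a $p$-adic $L$-function are zeros of the characteristic ideal of a Selmer group. So it bounds Selmer groups from \emph{below}, and it reaches $\chi$ only together with all its powers, through base change to $F_\chi$. We show that it nevertheless gives an \emph{upper} bound for the single character $\chi$.

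The idea is as follows. Choose $p$ such that the algebraic part of $L(E,\chi,1)$ is a $p$-adic unit, and suppose that the mod $p$ Selmer group of the twist is non-zero. We twist further by characters of order $p^m$ that ramify at two primes $\fl$ and $\fq$. Put $\pi=\zeta_p-1$. The Euler factor at $\fl$ forces each twisted cyclotomic $p$-adic $L$-function to have a zero in the disc $|X|\le|\pi|$. On the algebraic side, a non-zero Selmer class moves the corresponding zero just outside this disc. The prime $\fq$ removes the zeros that the other powers of $\chi$ could contribute. For large $m$ there are then more analytic zeros in the disc than Wan's theorem allows.

Several ingredients have earlier sources. The prime $\fl$ is a Kolyvagin prime, and the local condition that arises there is a transverse condition of the kind used in \cite{MR}. That Euler factors produce zeros under congruences is the mechanism of Kida's formula and of \cite{GV}. Wan's theorem is applied over auxiliary base changes in \cite{Wan} and \cite{BCS}, where the upper bounds come from Euler systems. The choice of $\fq$ by means of cochains and commutators appears in the work of Xu \cite[\S4]{Xu}, who traces it to \cite{Op} and to work of Fan and Wan. We prove the variant that we need. The new step is the comparison of zeros in \S\ref{sec:main}.

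\subsection{Setup}

For each prime $p$ we fix an isomorphism $\CC\cong\overline\QQ_p$; any choice will do. We write $G_v\supset I_v$ for the decomposition and inertia groups at a place $v$, and $\Fr_v$ for an arithmetic Frobenius.

\begin{defn}
\leavevmode
\begin{enumerate}
\item[i)] Let $k/F$ be a finite extension and $\xi$ a finite order character of $G_k$. We write $L(E/k,\xi,s)$ for the twisted $L$-function, normalized so that the coefficient $a_w(E)$ is multiplied by $\xi(\Fr_w)$. We omit $k$ if $k=F$.
\item[ii)] We write $k_\cyc$ for the cyclotomic $\ZZ_p$-extension of $k$.
\item[iii)] We put $T=T_pE$. If $E$ has good ordinary reduction at $w\mid p$, then $T_w^-$ is the unramified rank one quotient of $T$, and $\alpha_w\in\ZZ_p^\times$ is the eigenvalue of $\Fr_w$ on it.
\item[iv)] Pontryagin duals carry the contragredient action. We write $\Fitt$ for the initial Fitting ideal, and $\doteq$ for equality up to a unit in an Iwasawa algebra with $p$ inverted.
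\end{enumerate}
\end{defn}

\subsection{Main results}

\begin{theorem}\label{thm:A}
Let $F$ be a totally real field, $E/F$ a modular elliptic curve without complex multiplication, and $\chi$ a finite order character of $G_F$. Suppose that $L(E,\chi,1)\ne0$.
\begin{enumerate}
\item[i)] The $\chi$-eigenspace of $E(F_\chi)\otimes\CC$ is zero.
\item[ii)] Suppose that $\chi^2\ne1$. There is a set of primes $p$ of positive density, all split in $\QQ(\chi)$, for which the $\chi$-eigenspace of $\Sel_{p^\infty}(E/F_\chi)$ is zero. The same then holds for the $p$-primary Tate--Shafarevich group.
\end{enumerate}
\end{theorem}

Modularity is automatic if $F$ is quadratic \cite{FLS} or cubic \cite{DNS}, and for every $F$ if $E$ is defined over $\QQ$ \cite{Die}.

\begin{corollary}\label{cor:B}
Let $F$ and $E$ be as in Theorem~\ref{thm:A} and let $L/F$ be a finite abelian extension. If $L(E/L,1)\neq0$, then $E(L)$ is finite.
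\end{corollary}

The next statement is unconditional, and applies to Artin representations of arbitrarily large dimension.

\begin{corollary}\label{cor:C}
Let $E/\QQ$ be an elliptic curve without complex multiplication. Let $\rho$ be an Artin representation of $G_\QQ$ induced from a character of a totally real field. Then
\[
L(E,\rho,1)\ne0\quad\Longrightarrow\quad \Hom_{G_\QQ}\bigl(\rho,E(\overline\QQ)\otimes\CC\bigr)=0 .
\]
In particular, this holds for every irreducible representation of $\Gal(L/\QQ)$ when $L$ is totally real and $\Gal(L/\QQ)$ is supersolvable.
\end{corollary}

\begin{remark}
We do not treat curves with complex multiplication. We also make no claim about the Tate--Shafarevich group at primes outside the set in Theorem~\ref{thm:A}(ii).
\end{remark}

\subsection{Overview}
\begin{itemize}
\item In \S\ref{sec:objects} we choose a CM field and the prime $p$, and introduce the $p$-adic $L$-functions and Selmer groups.
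\item In \S\ref{sec:prior} we state the results of Wan, Cornut--Vatsal and Nekov\'a\v{r} that we use.
\item In \S\ref{sec:main} we count zeros on both sides and deduce the main results.
\item In Appendix~\ref{app} we construct the primes $\fl$ and $\fq$.
\end{itemize}

\section{Selmer groups and $p$-adic $L$-functions}\label{sec:objects}

Until \S\ref{subsec:final}, and throughout Appendix~\ref{app}, we assume:
\begin{enumerate}
\item[\textbf{(H)}] $\chi$ is totally even, $\chi^2\ne1$, and $L(E,\chi,1)\ne0$.
\end{enumerate}

\subsection{Auxiliary fields}

\begin{theorem}[Friedberg--Hoffstein {\cite[Theorem A]{FH}}]\label{thm:FH}
Let $\Pi$ be a unitary cuspidal automorphic representation of $\GL_2$ over a number field which is not self-contragredient. There are infinitely many quadratic characters $\varepsilon$, with prescribed components at finitely many places, such that $L(1/2,\Pi\otimes\varepsilon)\neq0$.
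\end{theorem}

This applies to the twist of $E$ by $\chi$, because $\chi^2\ne1$ and $E$ has no complex multiplication.

\begin{defn}\label{def:fields}
\leavevmode
\begin{enumerate}
\item[i)] If $\chi$ has even order, put $F_0=F_\chi$. Otherwise let $F_0$ be the compositum of $F_\chi$ with a totally real quadratic extension of $F$. In both cases $F_0/F$ is totally real and cyclic of even degree.
\item[ii)] By Theorem~\ref{thm:FH}, choose a totally imaginary quadratic extension $K/F$, with character $\varepsilon$, such that $L(E,\chi\varepsilon,1)\ne0$. We require $K$ to be split at each prime that divides the conductor of $E$ or lies below a prime of $F_0$ ramified over $\QQ$. We also require it to be ramified at some other finite prime.
\item[iii)] Put $K_0=KF_0$ and $\Delta=\Gal(K_0/F)$. Let $\widehat\Delta$ be the character group of $\Delta$, and let $\sigma$ be a generator of $\Gal(K_0/K)$. Put
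\[
J=\{\chi,\ \chi^{-1},\ \chi\varepsilon,\ \chi^{-1}\varepsilon\}=\{\eta\in\widehat\Delta:\ \eta(\sigma)=\chi(\sigma)^{\pm1}\}.
\]
\item[iv)] Let $S$ be the set of primes of $F$ that divide the conductor of $E$ or lie below a prime of $K_0$ ramified over $\QQ$.
\end{enumerate}
\end{defn}

The set $J$ has four elements. By complex conjugation, $L(E,\eta,1)\ne0$ for all $\eta\in J$.

\subsection{$p$-adic $L$-functions}

Let $k$ be $F$ or a CM field abelian over $F$. The curve $E$ is modular over $k$ by cyclic base change. Let $p$ be an odd prime which splits completely in $k$ and lies below no prime of $S$, and suppose that $E$ is ordinary above $p$. For a finite order character $\xi$ of $G_k$, with conductor $\ff(\xi)$ and root number $W(\xi)$, put
\[
L^*(k,\xi)=W(\xi)\,\bN\ff(\xi)^{1/2}\prod_{w\mid p}\alpha_w^{-\ord_w\ff(\xi)}\cdot L_S(E/k,\xi^{-1},1).
\]
The subscript $S$ means that the Euler factors above $S$ are removed. Up to a power of $i$ that depends only on the signature, $W(\xi)\bN\ff(\xi)^{1/2}$ is the Gauss sum of $\xi$.

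The following is the construction of $p$-adic $L$-functions by modular symbols. It is due to Manin \cite{Ma} for totally real fields and to Haran \cite{Ha} in general; see also \cite{BSW}. For CM fields it also follows from \cite{Hi}.

\begin{theorem}\label{thm:Lp}
Let $k_\infty/k$ be a $\ZZ_p^r$-extension containing $k_\cyc$, and suppose that $\xi$ is unramified above $p$. There are an element $\cL(k,\xi)\in\ZZ_p[[\Gal(k_\infty/k)]]\otimes\overline\QQ_p$ and a constant $C\neq0$ such that
\[
\cL(k,\xi)(\kappa)=C\cdot L^*(k,\xi\kappa)
\]
for all finite order characters $\kappa$ of $\Gal(k_\infty/k)$ that are ramified at every prime above $p$.
\end{theorem}

These $\kappa$ are Zariski dense. So $\cL(k,\xi)$ is unique up to a scalar, and is compatible with shrinking $k_\infty$. Now let $k'/k$ be an extension of two such fields, linearly disjoint from $k_\infty$, with $p$ split completely in $k'$. Root numbers and $L$-functions are inductive. Together with the conductor--discriminant formula, this gives
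\begin{equation}\label{eq:factor}
\cL(k',\xi)\doteq\prod_{\eta:\,\Gal(k'/k)\to\CC^\times}\cL(k,\xi\eta)\qquad\text{on }\Gal(k'k_\infty/k')=\Gal(k_\infty/k).
\end{equation}

Over $F$ we also need congruences between different twists. They come from the Stickelberger elements of Mazur and Tate \cite{MT}, which are constructed for Hilbert modular forms in \cite{BG}; see also \cite{Ma,Dim}. We state their integrality, interpolation formula and norm relation after ordinary $p$-stabilization. For a squarefree ideal $\fr$ of $F$ prime to $p$ and $S$, let $G(\fr)$ be the Galois group of the maximal abelian pro-$p$ extension of $F$ unramified outside $p\fr$.

\begin{theorem}\label{thm:MT}
Let $\eta\in\widehat\Delta$. There is a period $\Omega_\eta\in\CC^\times$, independent of $p$, with $L^*(F,\eta)/\Omega_\eta\in\QQ(\eta)$. For all but finitely many $p$ as above, there are elements $\Theta_{\eta,\fr}\in\ZZ_p[\eta][[G(\fr)]]$, one for each $\fr$, with the following properties.
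\begin{enumerate}
\item[i)] Let $\nu$ be a finite order character of $G(\fr)$ of conductor $\fr$. The measure $\kappa\mapsto\Theta_{\eta,\fr}(\nu\kappa)$ on $\Gal(F_\cyc/F)$ is $\doteq\cL(F,\eta\nu)$.
\item[ii)] Up to multiplication by an element of $G(\fr)$, the image of $\Theta_{\eta,\fr\fl}$ in $\ZZ_p[\eta][[G(\fr)]]$ is
\[
\bigl(a_\fl(E)-\eta(\Fr_\fl)\Fr_\fl-\eta(\Fr_\fl)^{-1}\Fr_\fl^{-1}\bigr)\,\Theta_{\eta,\fr}.
\]
\item[iii)] The value of $\Theta_{\eta,1}$ at the trivial character is
\[
\prod_{v\mid p}\bigl(1-\eta(\Fr_v)\alpha_v^{-1}\bigr)\bigl(1-\eta(\Fr_v)^{-1}\alpha_v^{-1}\bigr)\cdot L^*(F,\eta)/\Omega_\eta .
\]
\end{enumerate}
\end{theorem}

\subsection{Admissible primes}

\begin{defn}\label{def:adm}
A prime $p\geq7$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[\textbf{(P1)}] $p$ splits completely in $K_0(\mu_{|\Delta|})$ and lies below no prime of $S$.
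\item[\textbf{(P2)}] The map $G_{K_0}\to\Aut(T)$ is surjective.
\item[\textbf{(P3)}] $a_v(E)\not\equiv0,1\pmod p$ for all $v\mid p$.
\item[\textbf{(P4)}] For each prime $w$ of $K_0$ above $S$ we have $E(K_{0,w})[p]=0$ and $p\nmid(\bN w)^2-1$. If $\ord_w(j_E)<0$, we also have $p\nmid\ord_w(j_E)$.
\item[\textbf{(P5)}] For $\eta\in J$, Theorem~\ref{thm:MT} holds at $p$, and $L^*(F,\eta)/\Omega_\eta$ is a unit at all primes above $p$.
\end{enumerate}
\end{defn}

The admissible primes have positive density. Indeed, (P1) defines a set of positive density. Conditions (P2), (P4) and (P5) remove finitely many primes from it; for (P2) this is Serre's open image theorem \cite{Se}. By the Hasse bound, (P3) only excludes $a_v(E)\in\{0,1\}$. This is a condition of density zero, by \cite{Se} and the Chebotarev density theorem.

We fix an admissible prime $p$ and put $\Sigma=S\cup\{v\mid p\infty\}$. Then $p\nmid|\Delta|$, and the characters of $\Delta$ take values in $\ZZ_p^\times$.

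\subsection{Selmer groups}

\begin{defn}\label{def:Sel}
\leavevmode
\begin{enumerate}
\item[i)] Let $\fr$ be an ideal of $F$. Let $N=T\otimes_{\ZZ_p}N_0$ be a $G_F$-module unramified outside $\Sigma$ and $\fr$, and put $N_w^-=T_w^-\otimes N_0$ for $w\mid p$. For an algebraic extension $L/F$, let $\Sel^\fr(L,N)$ be the group of classes in $H^1(L,N)$ which are unramified outside $\Sigma$ and $\fr$ and vanish in $H^1(L_w,N_w^-)$ for all $w\mid p$. We omit $\fr$ if $\fr=1$.
\item[ii)] Let $\fX(L)$ be the Pontryagin dual of $\Sel(L,E[p^\infty])$.
\item[iii)] For $\eta\in\widehat\Delta$ put $M_\eta=E[p]\otimes\eta$, $\Sel(\eta)=\Sel(F,M_\eta)$ and $h_\eta=\dim_{\FF_p}\Sel(\eta)$. Put $h=\sum_\eta h_\eta$.
\end{enumerate}
\end{defn}

The Weil pairing $\langle\ ,\ \rangle$ identifies $M_{\eta^{-1}}$ with $\Hom(M_\eta,\mu_p)$.

\begin{lemma}\label{lem:res}
Let $\eta\in\widehat\Delta$.
\begin{enumerate}
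\item[i)] $H^1(F_v,M_\eta)=0$ for $v\in S$.
\item[ii)] The local conditions defining $\Sel(\eta)$ and $\Sel(\eta^{-1})$ are orthogonal complements, and $h_\eta=h_{\eta^{-1}}$.
\item[iii)] $\Sel(\eta)$ is the $\eta^{-1}$-eigenspace of the $p$-Selmer group of $E$ over $K_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (P4), neither $M_\eta$ nor its dual has invariants at $v\in S$. Local duality and the Euler characteristic formula give (i).

Let $v\mid p$. Then $F_v=\QQ_p$ and $\eta$ is trivial on $G_v$. By (P3), neither graded piece of $M_\eta$ is isomorphic to $\FF_p$ or $\mu_p$. So $H^1(F_v,M_\eta)$ has dimension two, and the local condition is the line coming from the formal group. This line is isotropic. It equals the Kummer image, because the reduction of $E$ has no rational point of order $p$.

Part (iii) follows, since $p\nmid|\Delta|$. So does the orthogonality in (ii). In the Greenberg--Wiles formula for $h_\eta-h_{\eta^{-1}}$, each place above $p$ contributes $1$, each real place contributes $-1$, and all other terms vanish.
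\end{proof}

\begin{lemma}\label{lem:control}
Let $N=T\otimes N_0$ be discrete and $p$-primary, with $G_{K_0}$ acting on $N_0$ through a pro-$p$ group. Let $L\subset L'$ be abelian extensions of $F$ such that $L'K_0/K_0$ is pro-$p$.
\begin{enumerate}
\item[i)] If $L'/L$ is unramified outside $p$, then $\Sel^\fr(L,N)=\Sel^\fr(L',N)^{\Gal(L'/L)}$.
\item[ii)] If $N$ is a divisible module over the ring of integers $\cO$ of a $p$-adic field and $0\neq a\in\cO$, then $\Sel^\fr(L,N[a])=\Sel^\fr(L,N)[a]$.
\end{enumerate}
\end{lemma}

\begin{proof}
A pro-$p$ group acting on a non-zero discrete $p$-primary module has a non-zero fixed vector. Hence (P2) and (P3) give $H^0(L',N)=0$ and $H^0(L'_w,N_w^-)=0$ for $w\mid p$. Now use the inflation--restriction sequence for (i), and the cohomology sequence of multiplication by $a$ for (ii), both globally and at the places above $p$.
\end{proof}

By Nakayama's lemma, the dual Selmer groups below are therefore finitely generated over the relevant Iwasawa algebras. Let $L\supset K_{0,\cyc}$ be an abelian pro-$p$ extension of $K_0$. By (P3) and (P4), $\Sel(L,E[p^\infty])$ is the usual ordinary Selmer group, as defined in \cite[\S2.1]{BCS}.

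\section{Iwasawa theory over CM fields: Prior work}\label{sec:prior}

Fix a prime $\mathfrak p\mid p$ of $F_0$. It has degree one, so the ring class tower of $K_0$ of conductor $\mathfrak p^\infty$ contains a unique $\ZZ_p$-extension $K_\ac$ of $K_0$. Put $K_\infty=K_{0,\cyc}K_\ac$. We fix a generator $\gamma$ of $\Gal(F_\cyc/F)$ and write
\[
\ZZ_p[[\Gal(K_\infty/K_0)]]=\ZZ_p[[X,Y]],
\]
in such a way that $Y=0$ is the cyclotomic quotient and $1+X$ maps to $\gamma$.

\subsection{The Eisenstein congruence divisibility}

\begin{theorem}[Wan]\label{thm:Wan}
Let $k^+$ be a totally real field of even degree $d$, let $k/k^+$ be a totally imaginary quadratic extension, and let $E/k^+$ be a modular elliptic curve. Let $p\ge7$, and let $\widetilde k$ be the compositum of $k_\cyc$ with the anticyclotomic $\ZZ_p^d$-extension of $k$. Assume the following.
\begin{enumerate}
\item[\textbf{(W1)}] $p$ is unramified in $k^+$, the curve $E$ has good ordinary reduction above $p$, and $G_k\to\Aut(E[p])$ is surjective.
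\item[\textbf{(W2)}] Every prime of $k^+$ dividing $p$, the conductor of $E$ or the different of $k^+/\QQ$ splits in $k$. Some finite prime ramifies in $k/k^+$.
\item[\textbf{(W3)}] At each prime $v$ of bad reduction, $p\nmid(\bN v)^2-1$. If $\ord_v(j_E)<0$, then $p\nmid\ord_v(j_E)$.
\end{enumerate}
Then, after inverting $p$, the $p$-adic $L$-function of $E$ over $\widetilde k/k$ divides every element of the Fitting ideal of the dual ordinary Selmer group of $E$ over $\widetilde k$.
\end{theorem}

This is \cite[Theorem 3]{Wan}, specialized to weight two as in \cite[\S\S2--3]{BCS}. Wan's statement concerns characteristic ideals over a Hida family. The Fitting ideal lies in the characteristic ideal and commutes with specialization. His sign condition holds because $d$ is even and all bad primes split. Conditions (W1) and (W3) give the hypotheses listed in \cite[\S3.1]{BCS}, with $E$ itself providing the minimal modular lifting.

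\begin{corollary}\label{cor:Wan}
Let $F'$ be a finite abelian extension of $F$ which is a $p$-extension of $F_0$, and put $K'=KF'$. Suppose that:
\begin{itemize}
\item the places of $F_0$ above $\Sigma$ split completely in $F'$;
\item the primes of $F$ that ramify in $F'$ split in $K$;
\item $K'\cap K_\infty=K_0$.
\end{itemize}
Then $\cL(K',1)$ divides every element of $\Fitt\fX(K'K_\infty)$ in $\ZZ_p[[X,Y]]\otimes\overline\QQ_p$.
\end{corollary}

\begin{proof}
We apply Theorem~\ref{thm:Wan} to $K'/F'$. Condition (W1) follows from (P1)--(P3), since $\GL_2(\FF_p)$ has no quotient of order $p$. Condition (W2) follows from Definition~\ref{def:fields}(ii) and our assumptions, and (W3) follows from (P4).

The Euler factors above $S$ are units in the Iwasawa algebra, by (P4). The interpolation formula \cite[Theorem 82]{Wan} therefore identifies Wan's function with $\cL(K',1)$ up to a unit. The choice between $\kappa$ and $\kappa^{-1}$ in the conventions is immaterial, by the functional equation.

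Finally, by Lemma~\ref{lem:control}(i), $\fX(K'K_\infty)$ is the module of coinvariants of $\fX(\widetilde{K'})$ under $\Gal(\widetilde{K'}/K'K_\infty)$. Fitting ideals commute with base change.
\end{proof}

\subsection{Torsion over the base field}

Corollary~\ref{cor:Wan} has content only when the Fitting ideal is non-zero. The next theorem is the reason for keeping the anticyclotomic variable $Y$.

\begin{theorem}[Cornut--Vatsal, Nekov\'a\v{r}]\label{thm:CVN}
Recall that $F_0$ has even degree, that $E$ has no complex multiplication, and that the bad primes of $E/F_0$ split in $K_0$.
\begin{enumerate}
\item[i)] There is a finite order character $\nu$ of $\Gal(K_\ac/K_0)$ with $L(E/K_0,\nu,1)\ne0$.
\item[ii)] Suppose that some element of $G_{F_0}\smallsetminus G_{K_0}$ acts on $T$ with eigenvalues $1$ and $\lambda$, where $\lambda^2\ne1$. Then the Bloch--Kato Selmer group $H^1_{\rm f}(K_0,T\otimes\overline\QQ_p(\nu))$ vanishes for every $\nu$ as in {\rm (i)}.
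\end{enumerate}
\end{theorem}

Part (i) is \cite[Theorem 1.4]{CV} and part (ii) is \cite[Theorem A]{Ne}.

\begin{corollary}\label{cor:tors}
The ideal $\Fitt\fX(K_\infty)\subset\ZZ_p[[X,Y]]$ is non-zero.
\end{corollary}

\begin{proof}
The element required in (ii) exists by (P2). Since no $\alpha_w$ is a root of unity, the Bloch--Kato conditions above $p$ are the ordinary ones. By Lemma~\ref{lem:control}(i), the specialization of $\fX(K_\infty)$ at $\nu$ is finite.
\end{proof}

\section{The zero-counting argument and results}\label{sec:main}

\subsection{An auxiliary cyclic extension}

The following two propositions are proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:l}
There are a prime $\fl\notin\Sigma$ of $F$ and a character $\psi:G_F\to\ZZ/p$ such that:
\begin{enumerate}
\item[i)] $\psi$ is ramified exactly at $\fl$, and is trivial on $G_v$ for $v\in\Sigma$.
\item[ii)] $\Fr_\fl$ maps to $\sigma\in\Delta$ and has eigenvalues $\chi(\sigma)^{\pm1}$ on $E[p]$. Moreover $\bN\fl\equiv1\pmod p$ and $\bN\fl\not\equiv1\pmod{p^2}$.
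\item[iii)] If $\eta\in J$ and $h_\eta>0$, then $\res_\fl:\Sel(\eta)\to H^1(F_\fl,M_\eta)$ is non-zero.
\end{enumerate}
\end{proposition}

We fix $\fl$ and $\psi$. By (ii), $H^1(F_\fl,M_\eta)=0$ for $\eta\notin J$. For $\eta\in J$, the eigenvalues of $\Fr_\fl$ on $M_\eta$ are $1$ and $\eta(\sigma)^2\neq1$, so $H^1_{\rm ur}(F_\fl,M_\eta)$ is a line. Put
\[
\Sel_\fl(\eta)=\ker\bigl(\res_\fl:\Sel(\eta)\to H^1(F_\fl,M_\eta)\bigr).
\]
By (iii) and Lemma~\ref{lem:res}(ii), $\Sel_\fl(\eta)$ and $\Sel_\fl(\eta^{-1})$ have the same dimension.

Given a character $\phi:G_F\to\ZZ/p^m$, let $M_\eta[\phi]$ be the module $M_\eta\otimes\FF_p[e]/(e^2)$, with $g\in G_F$ acting on the second factor by $1+\phi(g)e$. Setting $e=0$ gives a map $M_\eta[\phi]\to M_\eta$.

\begin{proposition}\label{prop:q}
For each $m\ge2$ there are a prime $\fq\notin\Sigma\cup\{\fl\}$ and a surjective character $\phi:G_F\to\ZZ/p^m$ such that, for all $\eta\in\widehat\Delta$:
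\begin{enumerate}
\item[i)] $\phi$ is totally ramified at $\fq$, unramified elsewhere, and trivial on $G_v$ for $v\in\Sigma\cup\{\fl\}$.
\item[ii)] $\fq$ splits completely in $K_0$, and $\Fr_\fq=-1$ on $E[p]$. In particular $H^1(F_\fq,M_\eta)=0$.
\item[iii)] The map $\Sel^{\fq}(F,M_\eta[\phi])\to H^1(F,M_\eta)$ is zero.
\item[iv)] The image of $\Sel^{\fl\fq}(F,M_\eta[\phi])\to H^1(F,M_\eta)$ meets $\Sel_\fl(\eta)$ only in $0$.
\end{enumerate}
\end{proposition}

\begin{defn}\label{def:theta}
Let $m\ge2$ and choose $\fq$ and $\phi$ as above.
\begin{enumerate}
\item[i)] Put $\theta=\phi+p^{m-1}\psi:G_F\to\ZZ/p^m$. For $\zeta\in\mu_{p^m}$, let $\zeta^\theta$ be the character $g\mapsto\zeta^{\theta(g)}$. Its conductor $\fr_\zeta$ is $\fl\fq$ if $\zeta$ is primitive, and $\fq$ if $\zeta\ne1$ is not primitive.
\item[ii)] Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\QQ_p(\mu_{p^m})$. For $\xi=\eta\zeta^\theta$ with $\eta\in\widehat\Delta$, put $A_\xi=E[p^\infty]\otimes\cO(\xi)$. Let $\fX(\xi)$ be the Pontryagin dual of $\Sel^{\fr_\zeta}(F_\cyc,A_\xi)$.
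\item[iii)] Put $\pi=\zeta_p-1$ and $\DD=\{t\in\overline\QQ_p:|t|\le|\pi|\}$. Write a non-zero $f\in\cO[[X,Y]][1/p]$ as $Y^{\ord_Yf}f_0$ with $f_0(X,0)\neq0$. Let $z(f)$ be the number of zeros of $f_0(X,0)$ in $\DD$, counted with multiplicity.
\item[iv)] Call $\eta\in\widehat\Delta$ \emph{exceptional} if $\eta\in J$ and $h_\eta=0$.
\end{enumerate}
\end{defn}

Both $\ord_Y$ and $z$ are non-negative and additive on products.

\subsection{Zeros of $p$-adic $L$-functions}

\begin{proposition}\label{prop:an}
If $\eta\in J$ and $\zeta\in\mu_{p^m}$ is primitive, then $\cL(F,\eta\zeta^\theta)$ has a zero in $\DD$.
\end{proposition}

\begin{proof}
We have $\eta(\Fr_\fq)=1$ and $a_\fq(E)\equiv-2\pmod p$. By Theorem~\ref{thm:MT}(ii)--(iii), (P3) and (P5), the value of $\Theta_{\eta,\fq}$ at the trivial character is a unit. Hence $\Theta_{\eta,\fq}$ is a unit of the local ring $\ZZ_p[[G(\fq)]]$.

Let $\kappa_X$ be the character $\gamma\mapsto1+X$ and put $f(X)=\Theta_{\eta,\fl\fq}(\zeta^\theta\kappa_X)\in\cO[[X]]$. Then $f\doteq\cL(F,\eta\zeta^\theta)$. We have $\zeta^\theta\equiv\zeta^\phi\pmod\pi$, and $\zeta^\phi$ is a character of $G(\fq)$ which is trivial on $\Fr_\fl$. By Theorem~\ref{thm:MT}(ii), $f$ is therefore congruent modulo $\pi$ to a unit times
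\[
P(X)=a_\fl(E)-u(1+X)^n-u^{-1}(1+X)^{-n},
\]
where $u=\eta(\sigma)$ and $\Fr_\fl$ acts on $F_\cyc$ as $\gamma^n$.

By Proposition~\ref{prop:l}(ii), $n\in\ZZ_p^\times$ and $a_\fl(E)\equiv u+u^{-1}\pmod p$. So $P(0)\equiv0\pmod p$, while $P'(0)=-n(u-u^{-1})$ is a unit. Thus $f(0)\in\pi\cO$ and $f'(0)\in\cO^\times$. By Hensel's lemma, $f$ has a zero in $\pi\cO$.
\end{proof}

\subsection{Zeros of Fitting ideals}

\begin{proposition}\label{prop:alg}
Let $\xi=\eta\zeta^\theta$, where $\eta\in\widehat\Delta$ and $\zeta$ has order $p^j$ with $1\le j\le m$. The Fitting ideal of $\fX(\xi)[1/p]$ over $\cO[[X]][1/p]$ contains a non-zero element $f_\xi$ such that:
\begin{enumerate}
\item[i)] $z(f_\xi)=0$ if $j=m$ and $\eta$ is not exceptional;
\item[ii)] $z(f_\xi)\le1$ if $j=m$ and $\eta$ is exceptional;
\item[iii)] $z(f_\xi)\le h_\eta/p^{j-1}$ if $j<m$.
\end{enumerate}
\end{proposition}

\begin{proof}
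Put $\delta=\zeta-1$.

\smallskip
\noindent i) Let $t\in\DD$. Enlarge $\cO$ so that $t\in\cO$, and let $\varpi$ be a uniformizer and $\FF$ the residue field. Let $\kappa$ be the character $\gamma\mapsto1+t$ and put $W=T\otimes\cO(\xi\kappa)$. By Lemma~\ref{lem:control}(i), $\fX(\xi)/(X-t)$ is dual to $\Sel^{\fl\fq}(F,W\otimes\QQ_p/\ZZ_p)$. It suffices to show that this group is finite for every $t\in\DD$. For then a generator of the Fitting ideal over the principal ideal domain $\cO[[X]][1/p]$ has no zero in $\DD$.

Suppose that the group is infinite. By Lemma~\ref{lem:control}(ii), its Tate module is $\Sel^{\fl\fq}(F,W)$. So there is a class $c\in\Sel^{\fl\fq}(F,W)$ whose reduction $x$ modulo $\varpi$ is non-zero. As $H^1(F_\fq,M_\eta)=0$, we have $x\in\Sel^\fl(F,M_\eta)\otimes\FF$.

\smallskip
\emph{Step 1: $x$ lies in $\Sel_\fl(\eta)\otimes\FF$.} This is clear if $\eta\notin J$. So let $\eta\in J$. Then $h_{\eta^{-1}}=h_\eta>0$, and by Proposition~\ref{prop:l}(iii) some $y\in\Sel(\eta^{-1})$ spans $H^1_{\rm ur}(F_\fl,M_{\eta^{-1}})$. By global reciprocity, $x$ and $y$ pair to zero at $\fl$. Hence $x$ is unramified at $\fl$.

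The eigenvalues of $\Fr_\fl$ on $T$ are distinct modulo $p$. So $W=\cO(\nu)\oplus\cO(\nu')$ as a $G_\fl$-module, where $\nu$ is residually trivial and $H^1(F_\fl,\FF(\nu'))=0$. The character $\nu$ is the product of three characters of $G_\fl$:
\begin{itemize}
\item an unramified character with values in $1+p\ZZ_p$;
\item the unramified character $\kappa$, with values in $1+t\cO$;
\item the character $\zeta^\theta$, which is ramified and takes values in $\mu_p$, because $\phi$ is trivial on $G_\fl$.
\end{itemize}
Since $|t|\le|\pi|$, we get $\nu\equiv1\pmod\pi$. Moreover $\nu(s)-1$ generates $\pi\cO$ for some $s\in I_\fl$.

Let $c_1:G_\fl\to\cO(\nu)$ be the first component of a cocycle representing $c$. Since $\nu$ is ramified, $H^1(F_\fl,\cO(\nu)[1/p])=0$. So $c_1$ becomes a coboundary after inverting $p$, which gives
\[
c_1(g)=\frac{\nu(g)-1}{\nu(s)-1}\,c_1(s)\qquad(g\in G_\fl).
\]
The fraction lies in $\cO$. We have $c_1(s)\equiv0\pmod\varpi$ because $x$ is unramified at $\fl$. Hence $c_1\equiv0\pmod\varpi$, and $\res_\fl x=0$.

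\smallskip
\emph{Step 2: $x$ lifts to $\Sel^{\fl\fq}(F,M_\eta[\phi])\otimes\FF$.} Since $m\ge2$, the elements $\pi$, $p$, $t$ and $\delta^2$ all lie in $\delta\varpi\cO$. Therefore
\[
\zeta^{\theta(g)}\kappa(g)\equiv1+\phi(g)\delta\pmod{\delta\varpi}.
\]
Choose an $\FF_p$-linear map $\lambda:\cO/\delta\varpi\to\FF$ such that $\lambda(\delta r)=\bar r$ for all $r\in\cO$. For $a\in\FF_p$, the map
\[
\cO\longrightarrow\FF[e]/(e^2),\qquad r\longmapsto\bar r+\lambda(r)e,
\]
turns multiplication by $1+a\delta$ into multiplication by $1+ae$. It thus induces a $G_F$-equivariant map $W\to M_\eta[\phi]\otimes\FF$, compatible with the filtrations above $p$. The image of $c$ is the required lift.

\smallskip
Steps 1 and 2 contradict Proposition~\ref{prop:q}(iv).

\smallskip
\noindent ii) By Lemma~\ref{lem:control}(i), the $\gamma$-invariants of $\Sel(F_\cyc,M_\eta)$ are $\Sel(\eta)=0$. Hence $\Sel(F_\cyc,M_\eta)=0$. The local cohomology of $M_\eta$ vanishes at the primes of $F_\cyc$ above $\fq$.

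By Proposition~\ref{prop:l}(ii), there is a single prime $w$ of $F_\cyc$ above $\fl$. So $\Sel^{\fl\fq}(F_\cyc,M_\eta)$ injects into $\Hom(I_w,M_\eta)^{G_w}$. This space is a line, because $\Fr_\fl$ acts trivially on $\mu_p$, and acts on $M_\eta$ with order prime to $p$ and with a simple eigenvalue $1$.

By Lemma~\ref{lem:control}(ii) and Nakayama's lemma, $\fX(\xi)$ is a cyclic $\cO$-module. Thus $X$ acts on it by some $a\in\cO$, and we take $f_\xi=X-a$.

\smallskip
\noindent iii) Fitting ideals commute with extension of scalars, so we may take $\cO=\ZZ_p[\zeta]$, with uniformizer $\delta$. Here $\zeta^\theta=\zeta^\phi$ and $p\in\delta^2\cO$. So $A_\xi[\delta^2]\cong M_\eta[\phi]$, and multiplication by $\delta$ from $A_\xi[\delta^2]$ to $A_\xi[\delta]$ corresponds to $M_\eta[\phi]\to M_\eta$.

By Proposition~\ref{prop:q}(iii) and Lemma~\ref{lem:control}(ii), every element of $\Sel^\fq(F,A_\xi)$ killed by $\delta^2$ is killed by $\delta$. Hence $\Sel^\fq(F,A_\xi)=\Sel(\eta)$, and $\fX(\xi)/X$ has length $h_\eta$. So the Fitting ideal contains some $f_\xi\in\cO[[X]]$ with $f_\xi(0)=\delta^{h_\eta}$. By Weierstrass preparation, $z(f_\xi)\ord_p\pi\le h_\eta\ord_p\delta$. Finally $\ord_p\pi=p^{j-1}\ord_p\delta$.
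\end{proof}

\subsection{Vanishing of the Selmer group}

\begin{theorem}\label{thm:vanish}
Assume {\rm (H)}. For every admissible prime $p$ we have $h_\chi=h_{\chi^{-1}}=0$.
\end{theorem}

\begin{proof}
Suppose that $h_\chi=h_{\chi^{-1}}>0$. Then at most two characters are exceptional. By Corollary~\ref{cor:tors}, we may fix a non-zero $f_1\in\Fitt\fX(K_\infty)$. It is independent of $m$.

Let $m\ge2$ and let $F_\theta$ be the field cut out by $\theta$. Put $F'=F_0F_\theta$, $K'=K_0F_\theta$ and $R=\cO[[X,Y]][1/p]$. The primes $\fl$ and $\fq$ split in $K$, and $\theta$ is trivial on $G_v$ for $v\in\Sigma$. Also $K'/K_0$ is totally ramified above $\fq$. So Corollary~\ref{cor:Wan} applies to $F'$. Decompose
\[
\fX(K'K_\infty)\otimes_{\ZZ_p[[X,Y]]}R=\bigoplus_{\zeta\in\mu_{p^m}}\fX_\zeta,
\]
where $\Gal(K'K_\infty/K_\infty)\cong\Gal(K'/K_0)$ acts on $\fX_\zeta$ by $\zeta^\theta$.

\smallskip
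\emph{The algebraic side.} Restriction and corestriction preserve the local conditions of Definition~\ref{def:Sel}. Hence $\fX_1\cong\fX(K_\infty)\otimes R$, and $f_1\in\Fitt\fX_1$.

Put $G=\Gal(K'_\cyc/F_\cyc)\cong\Delta\times\ZZ/p^m$. For each character $\xi=\eta\zeta^\theta$ of $G$, corestriction gives a map
\[
\Sel(K'_\cyc,E[p^\infty])\otimes\cO\longrightarrow\Sel^{\fr_\zeta}(F_\cyc,A_\xi).
\]
Its composite with restriction is $\sum_{g\in G}\xi(g)g$. Dualizing and using Lemma~\ref{lem:control}(i), we find that $\fX_\zeta/Y$ is a quotient of $\bigoplus_\eta\fX(\eta\zeta^\theta)[1/p]$. So for each $\zeta\ne1$ there is $f_\zeta\in\Fitt\fX_\zeta$ with
\[
f_\zeta(X,0)=\prod_{\eta\in\widehat\Delta}f_{\eta\zeta^\theta}\neq0 .
\]
Put $f=\prod_{\zeta\in\mu_{p^m}}f_\zeta$. This is a non-zero element of the Fitting ideal of $\fX(K'K_\infty)\otimes R$. Let $d_j=(p-1)p^{j-1}$ be the number of $\zeta$ of order $p^j$. By Proposition~\ref{prop:alg},
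\begin{equation}\label{eq:alg}
\ord_Yf=\ord_Yf_1,\qquad z(f)\le z(f_1)+(m-1)(p-1)h+2d_m .
\end{equation}

\smallskip
\emph{The analytic side.} Put $\cL_\zeta=\cL(K_0,\zeta^\theta)\in R$. By Corollary~\ref{cor:Wan} and \eqref{eq:factor}, $\prod_\zeta\cL_\zeta$ divides $f$. In particular no $\cL_\zeta$ is zero, and at most $\ord_Yf_1$ of them are divisible by $Y$. By \eqref{eq:factor} again,
\[
\cL_\zeta(X,0)\doteq\prod_{\eta\in\widehat\Delta}\cL(F,\eta\zeta^\theta).
\]
If $\zeta$ is primitive and $Y\nmid\cL_\zeta$, then Proposition~\ref{prop:an} gives $z(\cL_\zeta)\ge|J|=4$. Hence
\begin{equation}\label{eq:an}
z(f)\ge4\,(d_m-\ord_Yf_1).
\end{equation}

Combining \eqref{eq:alg} and \eqref{eq:an}, we obtain
\[
2(p-1)p^{m-1}\le z(f_1)+4\ord_Yf_1+(m-1)(p-1)h .
\]
Since $f_1$ and $h$ do not depend on $m$, this fails for large $m$.
\end{proof}

\subsection{Proofs of the main results}\label{subsec:final}

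In this subsection we do not assume (H).

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $\chi^2=1$, apply the known results to the twist of $E$ by $\chi$: \cite[Theorem A]{Zh} if $[F:\QQ]$ is odd, and \cite{Lo,Ne} if it is even.

Suppose that $\chi^2\ne1$. By weak approximation there is a character $\chi_\infty$ with $\chi_\infty^2=1$ and with the same signature as $\chi$. Let $E'$ be the twist of $E$ by $\chi_\infty$ and put $\chi'=\chi\chi_\infty$. The pair $(E',\chi')$ satisfies (H). Let $p$ be admissible for this pair. Since $|\Delta|$ is even, the order of $\chi$ divides $|\Delta|$, and so $p$ splits in $\QQ(\chi)$.

By Theorem~\ref{thm:vanish} and Lemma~\ref{lem:res}(iii), the $\chi'$-eigenspace of $\Sel_p(E'/K_0)$ is zero. Such an eigenspace does not change when the field is enlarged within abelian extensions of $F$ of degree prime to $p$. Over $K_0F_{\chi_\infty}$ the curves $E$ and $E'$ are isomorphic, and the isomorphism matches $\chi$-eigenspaces with $\chi'$-eigenspaces. So the $\chi$-eigenspace of $\Sel_p(E/F_\chi)$ is zero.

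This group surjects onto the $p$-torsion in the $\chi$-eigenspace of $\Sel_{p^\infty}(E/F_\chi)$, which proves (ii). Part (i) follows from the Kummer map.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:B} and \ref{cor:C}]
The function $L(E/L,s)$ is the product of the entire functions $L(E,\chi,s)$ over the characters $\chi$ of $\Gal(L/F)$. This gives Corollary~\ref{cor:B}.

For Corollary~\ref{cor:C}, write $\rho=\Ind_F^\QQ\chi$ with $F$ totally real. Every newform has a base change to every totally real field \cite{Die}, so $E/F$ is modular. We have $L(E,\rho,s)=L(E/F,\chi,s)$, and the claim follows from Theorem~\ref{thm:A} and Frobenius reciprocity. The last assertion holds because irreducible representations of supersolvable groups are monomial.
\end{proof}

\appendix

\section{The auxiliary primes}\label{app}

\subsection{Set up}

We keep the notation of \S\ref{sec:objects}. Let $F^{\sol}$ be the maximal solvable extension of $F$, and let $\bar\rho$ denote the action of $G_F$ on $E[p]$.

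\begin{lemma}\label{lem:cft}
Let $\Sigma'\supset\Sigma$ be a finite set of places such that the ring of $\Sigma'$-integers of $F$ is principal, and let $U$ be its unit group. Suppose that a prime $v_0\notin\Sigma'$ splits completely in $F(\mu_{p^m},U^{1/p^m})$. Then there is a surjective character $G_F\to\ZZ/p^m$ which is totally ramified at $v_0$, unramified elsewhere, and trivial on $G_v$ for all $v\in\Sigma'$.
\end{lemma}

\begin{proof}
The id\`ele class group is the quotient of $\prod_{v\in\Sigma'}F_v^\times\times\prod_{v\notin\Sigma'}\cO_{F_v}^\times$ by $U$. The splitting condition gives a surjection $\cO_{F_{v_0}}^\times\to\ZZ/p^m$ which kills $U$. Extend it trivially to the other factors.
\end{proof}

\begin{lemma}\label{lem:big}
For each $\eta\in\widehat\Delta$, let $x_{\eta,1},\dots,x_{\eta,h_\eta}$ be cocycles representing a basis of $\Sel(\eta)$. The homomorphism
\[
G_{F^\sol}\longrightarrow E[p]^h\rtimes\SL(E[p]),\qquad g\longmapsto\bigl((x_{\eta,i}(g))_{\eta,i},\ \bar\rho(g)\bigr)
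\]
is surjective.
\end{lemma}

\begin{proof}
The groups $\Sel(\eta)$ inject into distinct eigenspaces of $H^1(K_0,E[p])$. We have $H^1(\GL_2(\FF_p),E[p])=0$, since the centre contains $-1$. By (P2), the $x_{\eta,i}$ therefore restrict to linearly independent equivariant homomorphisms $G_{K_0(E[p])}\to E[p]$. As $E[p]$ is absolutely irreducible, they are jointly surjective onto $E[p]^h$.

So $G_{K_0}$ surjects onto $E[p]^h\rtimes\GL(E[p])$. The image of $G_{F^\sol}$ is the last term of the derived series of this group, which is the perfect group $E[p]^h\rtimes\SL(E[p])$.
\end{proof}

\subsection{The prime $\fl$}

\begin{proof}[Proof of Proposition~\ref{prop:l}]
Choose $\Sigma'$ and $U$ as in Lemma~\ref{lem:cft}. We claim that the fields
\[
K_0(\mu_p),\qquad F(\mu_p,U^{1/p}),\qquad F(\mu_{p^2})
\]
are linearly disjoint over $F(\mu_p)$. The first has Galois group $\Delta$ by (P1), and $|\Delta|$ is prime to $p$. The other two are $p$-extensions. The group $\Gal(F(\mu_p)/F)\cong\FF_p^\times$ acts on their Galois groups through the cyclotomic character and trivially, respectively. This proves the claim.

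So there is $g_0\in G_{F(\mu_p)}$ which acts as $\sigma$ on $K_0$, trivially on $U^{1/p}$, and non-trivially on $\mu_{p^2}$. For $g_1\in G_{F^\sol}$, the element $g=g_1g_0$ has the same properties, and
\[
\bar\rho(g)=\bar\rho(g_1)\bar\rho(g_0),\qquad x_{\eta,i}(g)=x_{\eta,i}(g_1)+\bar\rho(g_1)x_{\eta,i}(g_0).
\]
By Lemma~\ref{lem:big}, we can choose $\bar\rho(g_1)$ so that $\bar\rho(g)$ has eigenvalues $\chi(\sigma)^{\pm1}$. Then $(g-1)M_\eta$ is a line for $\eta\in J$. By the same lemma, we can also arrange that $x_{\eta,1}(g)\notin(g-1)M_\eta$ for each $\eta\in J$ with $h_\eta>0$.

By the Chebotarev density theorem, there is a prime $\fl\notin\Sigma'$ whose Frobenius agrees with $g$ on a finite Galois extension through which all these data factor. Then (ii) and (iii) hold, and Lemma~\ref{lem:cft} provides $\psi$.
\end{proof}

\subsection{The prime $\fq$}

Put $r_\eta=\dim\Sel_\fl(\eta)$, so that $r_\eta=r_{\eta^{-1}}$. We now choose the bases $x_{\eta,i}$ so that the first $r_\eta$ classes span $\Sel_\fl(\eta)$. We write $\mu_p$ additively. Fix a basis $P,Q$ of $E[p]$, and identify the group $\mu_p$ with $\FF_p$ by means of $\langle P,Q\rangle$.

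By Lemma~\ref{lem:res}(ii), the class of $x_{\eta,i}\cup x_{\eta^{-1},j}$ in $H^2(F,\mu_p)=\mathrm{Br}(F)[p]$ is everywhere locally trivial. It is therefore zero. Choose continuous cochains $b_{\eta,ij}:G_F\to\mu_p$ with
\[
db_{\eta,ij}=x_{\eta,i}\cup x_{\eta^{-1},j}.
\]
For $g\in G_F$ define the $h_\eta\times h_\eta$ matrix
\[
B_\eta(g)=\Bigl(b_{\eta,ij}(g)+\tfrac12\bigl\langle x_{\eta,i}(g),x_{\eta^{-1},j}(g)\bigr\rangle\Bigr)_{i,j}.
\]

\begin{lemma}\label{lem:B}
There is $g\in G_{F^\sol}$ with $\bar\rho(g)=-1$ such that, for every $\eta$, both $B_\eta(g)$ and its upper left $r_\eta\times r_\eta$ block are invertible.
\end{lemma}

\begin{proof}
Let $G'$ be the kernel of $\bar\rho$ on $G_{F^\sol}$. Let $Z\subset G'$ be the subgroup on which all the $x_{\eta,i}$ vanish. Write $(x,y,b)$ for any of the triples $(x_{\eta,i},x_{\eta^{-1},j},b_{\eta,ij})$. For $g_1,g_2\in G_{F^\sol}$, the relation $db=x\cup y$ reads
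\[
b(g_1g_2)=b(g_1)+b(g_2)-\langle x(g_1),g_1y(g_2)\rangle .
\]
So $b$ is a homomorphism on $Z$, and
\begin{equation}\label{eq:shift}
B_\eta(g\tau)=B_\eta(g)+\bigl(b_{\eta,ij}(\tau)\bigr)_{i,j}\qquad(g\in G_{F^\sol},\ \tau\in Z).
\end{equation}
For $g_1,g_2\in G'$, the commutator $\tau=g_1^{-1}g_2^{-1}g_1g_2$ lies in $Z$. Since $g_1g_2=g_2g_1\tau$, we have
\[
b(\tau)=b(g_1g_2)-b(g_2g_1)=\langle x(g_2),y(g_1)\rangle-\langle x(g_1),y(g_2)\rangle .
\]

Fix $\eta$ and $i$. By Lemma~\ref{lem:big}, choose $g_1\in G'$ on which $x_{\eta,i}$ takes the value $P$ and all other basis cocycles vanish. Choose $g_2\in G'$ on which $x_{\eta^{-1},i}$ takes the value $Q$ and all others vanish. If $\eta\ne\eta^{-1}$, then $b_{\eta,ii}(\tau)=b_{\eta^{-1},ii}(\tau)=-1$. If $\eta=\eta^{-1}$, then $b_{\eta,ii}(\tau)=-2$. All the other cochains vanish at $\tau$.

Now take any $g\in G_{F^\sol}$ with $\bar\rho(g)=-1$. By \eqref{eq:shift}, multiplying $g$ by elements of $Z$ adds arbitrary diagonal matrices $D_\eta$ to the $B_\eta(g)$, subject only to $D_\eta=D_{\eta^{-1}}$. The product of all the determinants in the statement is a polynomial in the free diagonal entries. It is non-zero, because each factor has a single monomial of top degree, with coefficient $1$. Its degree in each variable is at most $4<p$. Hence it takes a non-zero value at some $\FF_p$-point.
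\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:q}]
Let $L\supset K_0(E[p])$ be a finite Galois extension of $F$ through which all $x_{\eta,i}$ and $b_{\eta,ij}$ factor. Choose $\Sigma'$ and $U$ as in Lemma~\ref{lem:cft}, with $\Sigma'$ containing $\fl$ and the primes ramified in $L$. Let $g$ be as in Lemma~\ref{lem:B}.

By the Chebotarev density theorem, there are a prime $\fq\notin\Sigma'$ and a decomposition group $G_\fq$ such that $\Fr_\fq$ agrees with $g$ on $L(\mu_{p^m},U^{1/p^m})$. Since $g$ fixes $F^\sol$, the prime $\fq$ splits completely in $K_0(\mu_{p^m},U^{1/p^m})$. This gives (ii). Lemma~\ref{lem:cft} provides a character $\phi$ which satisfies (i) and is trivial on $G_v$ for all $v\in\Sigma'$. Let $\bar\phi$ be its reduction modulo $p$.

We prove (iii) and (iv) together. Take a class in $\Sel^\fq(F,M_\eta[\phi])$ in case (iii), and a class in $\Sel^{\fl\fq}(F,M_\eta[\phi])$ with image in $\Sel_\fl(\eta)$ in case (iv). In case (iii) the image lies in $\Sel(\eta)$, because $H^1(F_\fq,M_\eta)=0$. Put $r=h_\eta$ in case (iii) and $r=r_\eta$ in case (iv). We may represent the class by a cocycle $x+ex'$ with
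\[
x=\sum_{i\le r}a_ix_{\eta,i},\qquad dx'=-\bar\phi\cup x .
\]
We must show that all $a_i$ vanish.

Fix $j\le r$, and put $y=x_{\eta^{-1},j}$ and $b=\sum_{i\le r}a_ib_{\eta,ij}$. Then $db=x\cup y$, and so
\[
\omega=x'\cup y-\bar\phi\cup b
\]
is a $2$-cocycle with values in $\mu_p$. We compute its local invariants.

\smallskip
\emph{Places in $\Sigma'$.} Here $\bar\phi$ vanishes on $G_v$. So $x'$ is a cocycle on $G_v$, and $\omega=x'\cup y$. The classes of $x'$ and $y$ satisfy the local conditions of $\Sel(\eta)$ and $\Sel(\eta^{-1})$, except possibly when $v=\fl$ in case (iv). In that case $\res_\fl y=0$. By Lemma~\ref{lem:res}(ii), the invariant is always zero.

\smallskip
\emph{Places outside $\Sigma'\cup\{\fq\}$.} All the cochains factor through $G_v/I_v\cong\widehat\ZZ$, so the invariant is zero.

\smallskip
\emph{The place $\fq$.} On $G_\fq$ the cochains $x$, $y$ and $b$ are unramified, and $\Fr_\fq$ acts as $-1$ on $M_\eta$. So $x=dn$ on $G_\fq$, where $n=-\frac12x(g)\in M_\eta$. Then
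\[
x''=x'-\bar\phi\cup n\qquad\text{and}\qquad b'=b-n\cup y
\]
are $1$-cocycles on $G_\fq$, and $\omega=x''\cup y-\bar\phi\cup b'$. The first term is a coboundary, since $H^1(F_\fq,M_\eta)=0$. The cocycle $b'$ is an unramified homomorphism $G_\fq\to\mu_p$, and
\[
b'(\Fr_\fq)=b(g)+\tfrac12\langle x(g),y(g)\rangle=\sum_{i\le r}a_iB_\eta(g)_{ij}.
\]
The character $\bar\phi$ is ramified at $\fq$. By local duality, the invariant of $\bar\phi\cup b'$ is therefore zero only if $b'=0$.

\smallskip
The local invariants of $\omega$ sum to zero. Hence $\sum_{i\le r}a_iB_\eta(g)_{ij}=0$ for every $j\le r$. By Lemma~\ref{lem:B}, all $a_i$ vanish.
\end{proof}

\end{document}
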